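\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\newcommand{\J}{\mathcal J}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Electromagnetic and elastic resonances]{Scattering Resonances of Convex Obstacles for electromagnetic and elastic waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Maxwell's equations outside a perfect conductor, and isotropic elasticity outside a clamped or traction-free obstacle. For every smooth strictly convex obstacle in $\mathbb R^3$ we prove that the resonances in a cubic neighborhood of the real axis, other than the Rayleigh resonances, lie in explicit cubic bands. Each isolated group of bands obeys a Weyl law with the optimal remainder $O(r^{4/3})$.
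\end{abstract}
\maketitle

\section{Introduction and Statement of the Results}

This paper concerns the resonances of electromagnetic and elastic waves outside a strictly convex obstacle. For scalar waves, the resonances closest to the real axis are known to lie in cubic bands. We prove the corresponding result for the two classical systems, whose components are coupled at the boundary, and we count the resonances in the bands.

Let $\mathcal O\subset\mathbb R^3$ be a bounded convex obstacle with smooth boundary $X$, outer normal $\nu$ and exterior $\Omega$. We regard the second fundamental form $Q$ of $X$ as a function on $S^*X$ and assume $Q>0$. Put
\begin{equation}
\kappa=2^{-1/3}\cos(\pi/6)\min Q^{2/3},\qquad K=2^{-1/3}\cos(\pi/6)\max Q^{2/3}.
\end{equation}
We study an operator $\mathcal L$ on vector fields in $\Omega$, with a boundary condition $\mathcal Bu=0$, in three cases.
\begin{itemize}
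\item[(M)] \emph{Perfect conductor:} $\mathcal L=\curl\curl$, and $\mathcal Bu$ is the tangential part of $u|_X$.
\item[(C)] \emph{Clamped boundary:} $\mathcal L=-\mu_0\Delta-(\lambda_0+\mu_0)\nabla\Div$, and $\mathcal Bu=u|_X$.
\item[(F)] \emph{Free boundary:} $\mathcal L$ is as in (C), and $\mathcal Bu=\lambda_0(\Div u)\nu+\mu_0(\nabla u+\nabla u^t)\nu$.
\end{itemize}
The Lam\'e constants satisfy $\mu_0>0$ and $3\lambda_0+2\mu_0>0$, and the wave speeds are $c_S=\sqrt{\mu_0}<c_P=\sqrt{\lambda_0+2\mu_0}$. In case (M) we set $c_S=1$. The resolvent $\mathcal R(\lambda)=(\mathcal L-\lambda^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\Im\lambda>0$ to $\Re\lambda>0$, with poles of finite rank. These poles are the resonances. The multiplicity $m(\lambda)$ is the rank of the residue.

For (F), Stefanov and Vodev \cite{SV2} proved that for all $M$ and $N$ there are no resonances with $\Re\lambda$ large and
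\begin{equation}\label{log}
C_N|\lambda|^{-N}\le-\Im\lambda\le M\log|\lambda|,
\end{equation}
and that Rayleigh surface waves produce infinitely many resonances above this region. For (M), the nontrapping resolvent estimate was proved recently by Oltman, Spence, Wunsch and Zou \cite{OSWZ}. They use propagation of singularities and Vainberg's method, which also leads to logarithmic regions. To our knowledge, for general smooth strictly convex obstacles no resonance-free region of power type was known for any of the three problems, and the resonances below the logarithmic regions had not been located.

Let $-\zeta_j$ and $-\zeta_j'$ be the zeros of $\Ai$ and $\Ai'$, so that $0<\zeta_1'<\zeta_1<\zeta_2'<\cdots$. To each problem we attach a list $\mathcal M$ of pairs $(c,z)$, in which $j$ runs over the positive integers:
\begin{equation*}
\begin{array}{l|lll}
\text{(M)}&(1,\zeta_j)&(1,\zeta_j')&\\
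\text{(C)}&(c_S,\zeta_j)&(c_S,\zeta_j)&(c_P,\zeta_j)\\
\text{(F)},\ \lambda_0\ne0&(c_S,\zeta_j)&(c_S,\zeta_j')&(c_P,\zeta_j)\\
\text{(F)},\ \lambda_0=0&(c_S,\zeta_j)&(c_S,\zeta_j')&(c_P,\zeta_j').
\end{array}
\end{equation*}
The repeated pair in (C) is counted twice. We write $I(c,z)=[\kappa zc^{2/3},Kzc^{2/3}]$.

\begin{thm}\label{thm:bands}
For every $M>0$ there is $C>0$ with the following property. If $\lambda$ is a resonance of {\rm(M)}, {\rm(C)} or {\rm(F)} with $\Re\lambda\ge C$ and $0\le-\Im\lambda\le M(\Re\lambda)^{1/3}$, then either
\begin{equation}\label{band}
\kappa zc^{2/3}(\Re\lambda)^{1/3}-C\le-\Im\lambda\le Kzc^{2/3}(\Re\lambda)^{1/3}+C
\end{equation}
for some $(c,z)\in\mathcal M$, or we are in case {\rm(F)} and $-\Im\lambda\le C$.
\end{thm}

No pinching of the curvature is assumed here. In particular, $M\log|\lambda|$ in \eqref{log} can be replaced by $\kappa\zeta_1'c_S^{2/3}(\Re\lambda)^{1/3}-C$. Likewise, a perfect conductor has no resonances with $\Re\lambda\ge C$ and $-\Im\lambda\le\kappa\zeta_1'(\Re\lambda)^{1/3}-C$.

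\begin{thm}\label{thm:weyl}
Suppose that $0<y_1<y_2$ lie in none of the intervals $I(c,z)$, $(c,z)\in\mathcal M$. Then
\begin{equation}\label{weyl}
\begin{split}
\sum\{m(\lambda):\ &1\le\Re\lambda\le r,\ \ y_1(\Re\lambda)^{1/3}\le-\Im\lambda\le y_2(\Re\lambda)^{1/3}\}\\
&=\frac{\area(X)}{4\pi}\Bigg(\sum_{\substack{(c,z)\in\mathcal M\\ I(c,z)\subset(y_1,y_2)}}c^{-2}\Bigg)r^2+O(r^{4/3}).
\end{split}
\end{equation}
\end{thm}

As in the scalar case, the count requires gaps between the bands. For example, the first band of (M) is isolated when $\max Q/\min Q<(\zeta_1/\zeta_1')^{3/2}=3.47\ldots$. The proofs also cover the scalar Dirichlet and Robin problems in $\mathbb R^3$, with the lists $\{(1,\zeta_j)\}$ and $\{(1,\zeta_j')\}$. For these, \eqref{weyl} improves the remainder $o(r^2)$ of \cite{SZ2} and \cite{J2}.

Both theorems are sharp for the unit ball. There $\kappa=K$, so Theorem \ref{thm:weyl} shows that every band is occupied. Moreover, the resonances of (M) are the zeros of $h_l^{(1)}(\lambda)$ and $(\lambda h_l^{(1)}(\lambda))'$, $l\ge1$, with multiplicity $2l+1$. By \cite{Ol}, those in the band $(1,z)$ are $l+2^{-1/3}e^{-2\pi i/3}zl^{1/3}+O(1)$. Their counting function is $r^2+2^{-1/3}zr^{4/3}+O(r)$, so the exponent $4/3$ cannot be lowered.

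The subject began with the electromagnetic problem for the sphere, in the work of Watson \cite{W}, and creeping waves on other convex bodies were described formally by Levy and Keller \cite{LK}. In the scalar case, cubic resonance-free regions were obtained by Bardos--Lebeau--Rauch \cite{BLR} for analytic obstacles, and by Harg\'e--Lebeau \cite{HL}, Sj\"ostrand--Zworski \cite{SZ1} and Jin \cite{J1} for smooth ones. The bands and their Weyl law are due to Sj\"ostrand--Zworski \cite{SZ2} for the Dirichlet condition and to Jin \cite{J2} for the Neumann and Robin conditions. Sj\"ostrand \cite{Sj} described the Dirichlet-to-Neumann map above the first band. For elasticity, the ball is treated in \cite{SV1} and the Rayleigh resonances are counted in \cite{SjV}. See \cite{Wa} for Maxwell's equations and transparent balls.

\subsection*{Outline of the proof}
The starting point is the idea of \cite{J2}. One joins the complex scaled operator and the boundary operator into a single column, inverts its model on the half-line, and treats changes in the boundary row as perturbations. In \cite{J2} this turns a Robin condition into a perturbation of the Neumann condition. We use it to turn a coupled system into a perturbation of a direct sum of Dirichlet and Neumann problems.

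In Section \ref{sec:prelim} we reduce the systems to scalar Helmholtz equations coupled on $X$, and scale by the angle $\pi/3$ of \cite{HL}.

In Section \ref{sec:model} we study the model. Instead of adding Airy eigenfunctions as in the Grushin problems of \cite{SZ2,J2}, we choose a boundary row, holomorphic in $\lambda$, which makes the column invertible throughout the cubic region.

Section \ref{sec:calc} gives an elementary substitute for the second microlocal calculus of \cite{SZ2}. In Section \ref{sec:global} we use it to parametrize all outgoing Cauchy data without poles, and then to decouple the systems.

The theorems are proved in Section \ref{sec:proof}. The sharp remainder comes from deforming the curvature to a constant in the effective operator, together with a comparison argument of Markus--Matsaev type \cite{MM}.

\section{Preliminaries and reduction of the problem}\label{sec:prelim}

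\subsection{Resonances and their multiplicities}
The continuation of $\mathcal R$ is standard; see \cite{SV2} for elasticity. In case (M) we have $\mathcal R=(1+\lambda^{-2}\nabla\Div)\mathcal R_{\rm rel}$, where $\mathcal R_{\rm rel}$ is the resolvent of the vector Laplacian with relative boundary conditions; see \cite{OSWZ} for that operator.

Fix $\lambda_*$ with $\Re\lambda_*>0$. A \emph{germ} is a germ at $\lambda_*$ of a meromorphic function of $\lambda$, with values in smooth functions on $X$ or $\overline\Omega$. For $\Im\lambda>0$ let $\mathcal K(\lambda)g$ be the decaying solution of $(\mathcal L-\lambda^2)u=0$, $\mathcal Bu=g$. Let $E$ be a right inverse of $\mathcal B$ with values in $C_c^\infty(\overline\Omega)$, and let $\mathcal R_0$ be the free resolvent, which is holomorphic in $\Re\lambda>0$. Then
\begin{equation}\label{poisson}
\mathcal K=E-\mathcal R(\mathcal L-\lambda^2)E,\qquad \mathcal R(f|_\Omega)=(1-\mathcal K\mathcal B)\mathcal R_0f,\quad f\in C_c^\infty(\mathbb R^3).
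\end{equation}
The first formula continues $\mathcal K$ meromorphically.

\begin{lem}\label{lem:mult}
Let $\mathcal N$ be the space of principal parts of the germs $\mathcal Kg$ with $g$ holomorphic. Then $\dim\mathcal N=m(\lambda_*)$.
\end{lem}
\begin{proof}
By \eqref{poisson}, $\mathcal N$ consists of the principal parts of $\mathcal Rf$, with $f$ holomorphic and of compact support. Write the singular part of $\mathcal R$ as $\sum_{j\ge1}A_j(\lambda^2-\lambda_*^2)^{-j}$. Then $A_{j+1}=(\mathcal L-\lambda_*^2)A_j$, so the principal part of $\mathcal Rf$ is determined by the coefficient of $(\lambda^2-\lambda_*^2)^{-1}$. Also $A_{j+1}=A_j(\mathcal L-\lambda_*^2)$ on the dense subspace $C_c^\infty(\Omega)$. The ranks are finite, so the range of $A_1$ contains those of all $A_j$. Hence these coefficients fill exactly the range of $A_1$.
\end{proof}

The lemma holds for the scalar problems too. We write $m_D$ for the scalar Dirichlet multiplicity.

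\subsection{Reduction to scalar equations}
Let $U(k)$ be the Poisson operator of the scalar Dirichlet problem, and let $N(k)=\partial_\nu U(k)$. Put $k_P=\lambda/c_P$ and $k_S=\lambda/c_S$. A germ is \emph{$k$-outgoing} if its components have the form $U(k)f$ with $f$ a germ. Identities between meromorphic families of operators need only be checked for $\Im\lambda>0$, where decaying solutions are unique. This gives two facts.

(a) Derivatives of outgoing germs are outgoing. An outgoing germ is recovered from its Cauchy data by Green's formula, so it is holomorphic if and only if they are.

(b) The germs $u=\mathcal Kg$ are exactly the sums $\nabla\varphi+v$ in which $\varphi$ is $k_P$-outgoing, $v$ is $k_S$-outgoing and $\Div v=0$. Here $g=\mathcal Bu$ and $\varphi=-k_P^{-2}\Div u$. To read this as an operator identity, note that $1+k_S^{-2}\nabla\Div$ projects the $k_S$-outgoing fields onto the divergence-free ones.

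In case (M), $\varphi$ and all objects with the index $P$ are omitted, here and below.

\begin{lem}\label{lem:ext}
Let $\mathcal N'$ be the space of principal parts of pairs $(\varphi,v)$, $k_P$- and $k_S$-outgoing respectively, such that $\mathcal B(\nabla\varphi+v)$ and $\Div v|_X$ are holomorphic. Then $\dim\mathcal N'=m(\lambda_*)+m_D(\lambda_*/c_S)$.
\end{lem}
\begin{proof}
The map $(\varphi,v)\mapsto\psi=\Div v$ sends $\mathcal N'$ to the space $\mathcal N$ of the scalar Dirichlet problem. It is onto: given $\psi$, put $v_0=-k_S^{-2}\nabla\psi$, and subtract from $(0,v_0)$ the pair that represents $\mathcal K\mathcal Bv_0$. If $\psi$ is holomorphic, then $v+k_S^{-2}\nabla\psi$ is divergence-free and has the same principal part as $v$. So by (b) the kernel is isomorphic to the space $\mathcal N$ of the system.
\end{proof}

\subsection{Complex scaling}
Write the points of $\Omega$ as $x+y\nu(x)$, with $x\in X$ and $y>0$. Let $\sigma_1,\sigma_2>0$ be the principal curvatures, $H=\sigma_1+\sigma_2$ and $J=(1+\sigma_1y)(1+\sigma_2y)$. Then
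\[
-J^{1/2}\Delta J^{-1/2}=-\partial_y^2+R(y).
\]
The differential operators $R(y)$ on $X$ are holomorphic in $y$, and $(1+y)^2R(y)$ is a bounded family of second order operators for $\Re y\ge0$. At the covector $sq$, where $s>0$ and $q\in S^*X$, the principal symbol of $R(y)$ is $s^2G(q,y)$, with
\begin{equation}\label{G}
G(q,y)=\sum_{i=1}^2\frac{q_i^2}{(1+\sigma_iy)^2}=1-2yQ(q)+O(|y|^2).
\end{equation}
Here $q_i$ are the components of $q$ in principal directions. Set $\omega=e^{i\pi/3}$, $D=\sqrt{-\Delta_X}$ and
\[
P=-\omega^{-2}\partial_t^2+R(\omega t),\qquad \gamma_0u=u|_{t=0},\qquad\gamma_\nu u=(\omega^{-1}\partial_tu-\tfrac12Hu)|_{t=0}.
\]
These operators act on $\mathcal D=\{u:u,\ \partial_t^2u,\ (1+t)^{-2}D^2u\in L^2(\mathbb R_+\times X)\}$.

\begin{lem}\label{lem:scale}
For all $k$ with $\Im(\omega k)>0$ outside a discrete set, every solution $u\in\mathcal D$ of $(P-k^2)u=0$ satisfies $\gamma_\nu u=N(k)\gamma_0u$, and vanishes if $\gamma_0u=0$.
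\end{lem}
\begin{proof}
We use the dilation argument of \cite{AC}. Let $P_\eta$ be $P$ with $\omega$ replaced by $\eta$, where $\Re\eta>0$. Consider the form of $P_\eta-k^2$ on the space of $u$ with $u,\partial_tu,(1+t)^{-1}Du\in L^2$ and $\gamma_0u=0$.

By \eqref{G}, the terms of its principal part have arguments between $0$ and $-2\arg\eta$. So after multiplication by $\eta$ the form is coercive modulo $\|u\|_{L^2}^2$, and it is coercive for $k=i(L/\eta)^{1/2}$ with $L$ large. For large $t$, the form of $\eta^2P_\eta$ is a small perturbation of a nonnegative elliptic form. Thus, if $\Im(\eta k)>0$, a multiple of $P_\eta-k^2$ is coercive on functions supported there.

It follows that the Dirichlet problem is a holomorphic Fredholm family on the connected set $\{\Re\eta>0,\ \Im(\eta k)>0\}$, and for each $\eta$ it is invertible outside a discrete set of $k$. Its Dirichlet-to-Neumann map is meromorphic in $(\eta,k)$. For $\eta>0$ this map is $N(k)$, by the substitution $y=\eta t$. Hence it is $N(k)$ for all $\eta$.
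\end{proof}

\section{Model problems on the half-line}\label{sec:model}

\subsection{Parameters and Airy functions}
Fix $M$ and a small $\varepsilon>0$. From now on $r$ is large, and all estimates are uniform in $r$ and in
\[
\lambda\in\Lambda_r=\{|\Re\lambda-r|<2\varepsilon r,\ |\Im\lambda|<2Mr^{1/3}\}.
\]
Fix a speed $c$, and put $k=\lambda/c$, $k_0=\Re k$. For $s\ge0$ let
\[
w=\big(r^{8/3}+(s^2-k_0^2)^2\big)^{1/4},\qquad \delta=\frac{w^2}{r+s}\asymp r^{1/3}+|s-k_0|.
\]
The \emph{glancing zone} of $c$ is $|cs/r-1|\le5\varepsilon$. Let $\chi$ and $\tilde\chi$ be fixed smooth functions of $cs/r$ with values in $[0,1]$. We take $\chi=1$ for $|cs/r-1|\le3\varepsilon$ and $\chi=0$ for $|cs/r-1|\ge4\varepsilon$. We take $\tilde\chi=1$ for $|cs/r-1|\le5\varepsilon/2$, with support in $\{\chi=1\}$. Using the principal branch, put
\[
n=-\omega^{-1}\big(\omega^2(s^2-k^2)+C_1\tilde\chi r^{4/3}\big)^{1/2}.
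\]
For $C_1$ large, $n$ is holomorphic in $\lambda$ and $|n|\asymp w$. Where $\chi\ne1$ we have $n^2=s^2-k^2$ and $-\Re(\omega n)\asymp w\asymp\delta\asymp r+s$.

On $\supp\chi$ define
\[
\ell=(2Q(q)s^2)^{1/3},\qquad\zeta=\omega^2(s^2-k^2)/\ell^2.
\]
Then $\ell\asymp r^{2/3}$, $\langle\zeta\rangle\asymp w^2/\ell^2\asymp\delta/r^{1/3}$, and $|\Im(\omega^{-2}\zeta)|\le C_0-1$ for some $C_0$. The region
\[
\mathcal Z=\{\zeta:|\Im(\omega^{-2}\zeta)|\le C_0+|\zeta|/10\}
\]
meets $\mathbb R$ in a bounded set, and its large points satisfy $|\arg\zeta|\le3\pi/4$. Choose $\zeta_*>0$ outside $\mathcal Z$ and set
\[
A(\zeta)=\prod_{-\zeta_j\in\mathcal Z}\frac{\zeta+\zeta_j}{\zeta-\zeta_*},\qquad
\Phi(\tau,\zeta)=\frac{A(\zeta)}{\Ai(\zeta)}\Ai(\tau+\zeta),\qquad B(\zeta)=\partial_\tau\Phi(0,\zeta).
\]
The factor $A/\Ai$ is holomorphic and has no zeros on $\mathcal Z$. So the zeros of $A$ and $B$ in $\mathcal Z$ are simple, and they are the points $-\zeta_j$ and $-\zeta_j'$ respectively.

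Recall that $\Ai'(\zeta)/\Ai(\zeta)=-\zeta^{1/2}(1+O(|\zeta|^{-3/2}))$ for $|\arg\zeta|\le4\pi/5$. Hence, for large $\zeta\in\mathcal Z$,
\begin{equation}\label{AB}
A=1+O(|\zeta|^{-1}),\qquad B=-\zeta^{1/2}(1+O(|\zeta|^{-1})).
\end{equation}
Integrating the logarithmic derivative in $\tau$ also gives $|\Phi|\lesssim\exp(-\langle\zeta\rangle^{1/2}|\tau|/C)$. This holds for $\zeta\in\mathcal Z$, when $|\arg\tau|$ is small or $|\tau|\le\langle\zeta\rangle^{-1/2}$.

Our approximate outgoing solution and its Cauchy data are
\[
u_0(t)=\chi\,\Phi(\ell t,\zeta)+(1-\chi)e^{\omega nt},\qquad a=u_0(0),\qquad b=\omega^{-1}u_0'(0).
\]
By Cauchy's inequalities, for $i\le1$ and all $j,\mu$,
\begin{equation}\label{u0}
\begin{gathered}
|\partial_q^\mu\partial_s^i\partial_t^ju_0|\lesssim\delta^{-i}w^je^{-wt/C},\\
|\partial_q^\mu\partial_s^i(a-1)|+|\partial_q^\mu\partial_s^i(b/n-1)|\lesssim r^{1/3}\delta^{-1-i}.
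\end{gathered}
\end{equation}
Outside $\supp\chi$ we have $a=b/n=1$.

\subsection{The combined model operator}
Choose a rational function $\beta_0$, vanishing at infinity and with no pole except $\zeta_*$, such that $\beta_0B=1$ at the zeros of $A$. Put
\[
\beta=\chi\omega\ell^{-1}\beta_0(\zeta),\qquad\alpha=\frac{1-\beta b}{a},\qquad\gamma u=\alpha u(0)+\beta\omega^{-1}u'(0).
\]
The zeros of $a$ lie where $\chi=1$, and they are cancelled by the numerator. Thus $\alpha$ and $\beta$ are holomorphic in $\lambda$, and
\begin{equation}\label{row}
\gamma u_0=1,\qquad|\alpha-1|+w|\beta|\lesssim r^{2/3}/w.
\end{equation}
Outside $\supp\chi$ we have $\gamma u=u(0)$.

The model for $P-k^2$ is $p=-\omega^{-2}\partial_t^2+s^2G(q,\omega t)-k^2$. Let $\mathcal H_s$ be $H^2(\mathbb R_+)$ with the norm
\[
\|u\|_s^2=\|u''\|^2+\|Wu\|^2,\qquad W=\frac{w^2}{(1+t)^2}+r^2\hat t,\qquad\hat t=\frac t{1+t}.
\]
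Let $\mathcal H_s'$ be $L^2(\mathbb R_+)\times\mathbb C$, with the weight $w^{3/2}$ on $\mathbb C$. Note that $W\gtrsim\min(w^2,r^2)\ge r^{4/3}$. Since $W\gtrsim w^2$ on $[0,1]$, we also have
\begin{equation}\label{trace}
w^{3/2}|u(0)|+w^{1/2}|u'(0)|\lesssim\|u\|_s.
\end{equation}

\begin{lem}\label{lem:model}
For large $r$, the operator $\mathfrak p=\binom p\gamma:\mathcal H_s\to\mathcal H_s'$ is invertible. It and its inverse are bounded uniformly in $q,s,\lambda,r$.
\end{lem}
\begin{proof}
Let $V_0=s^2G(q,\omega t)-k_0^2$. By \eqref{G},
\[
|G|\asymp(1+t)^{-2},\qquad|G-1|\lesssim\hat t,\qquad-\Im G\gtrsim\hat t(1+t)^{-2}.
\]
Hence $|V_0|\gtrsim r^2\hat t$. Indeed, this is clear if $s^2|G|\le k_0^2/2$, and otherwise it follows from the imaginary part. Writing $V_0=(s^2-k_0^2)G+k_0^2(G-1)$, we obtain $|V_0|+r^{4/3}\asymp W$. Together with \eqref{row} and \eqref{trace}, this shows that $\mathfrak p$ is uniformly bounded.

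Put $V=V_0-iLr^{4/3}$, with $L$ large and fixed. Since $\Im V_0\le0$, we have $|V|\asymp W+Lr^{4/3}$ uniformly in $L$, and $\Re(\omega^2V)\ge-|V|/2$. Also $|V'|\lesssim r^2+W$. So $|V'|\le\eta|V|^{3/2}$, where $\eta$ is small when $L$ and $r$ are large.

Suppose $u(0)=0$, and let $x_0=\|Vu\|$, $x_1=\||V|^{1/2}u'\|$, $x_2=\|u''\|$. Integration by parts gives $x_1^2\le x_0x_2+\eta x_0x_1$ and
\[
\|-u''+\omega^2Vu\|^2\ge x_2^2+x_0^2-x_1^2-2\eta x_0x_1\ge\tfrac14(x_0^2+x_2^2).
\]
For general $u$ we subtract $u(0)e^{-wt}$ and use $\|e^{-wt}\|_s\lesssim w^{3/2}$. The result is
\begin{equation}\label{apriori}
\|u\|_s\lesssim\|pu\|+w^{3/2}|u(0)|+r^{4/3}\|u\|.
\end{equation}

Suppose now that $\|u\|_s=1$ and $\mathfrak pu\to0$ along a sequence of parameters with $r\to\infty$. If $w/r^{2/3}\to\infty$, then the right side of \eqref{apriori} tends to zero, by \eqref{row}, \eqref{trace} and the lower bound for $W$. This is impossible. So we may assume that $\chi=1$ and that $\zeta$ converges.

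The functions $\ell^{3/2}u(\tau/\ell)$ are bounded in $H^2$. They are also bounded in $L^2$ after multiplication by $\min(\tau,r^{2/3})$. Hence a subsequence converges in $L^2$ and in $C^1_{\rm loc}$, and by \eqref{apriori} the limit $u_\infty$ is not zero. By \eqref{G} and $\omega^3=-1$, it solves $-u_\infty''+(\tau+\zeta)u_\infty=0$. It is therefore a nonzero multiple of $\Phi(\cdot,\zeta)$. But it is annihilated by the limiting boundary functional
\[
u\mapsto\frac{1-\beta_0B}{A}(\zeta)\,u(0)+\beta_0(\zeta)u'(0),
\]
which takes the value $1$ on $\Phi$. This contradiction proves a uniform lower bound for $\mathfrak p$.

Finally, $\mathfrak p$ has index zero. It is a compact perturbation of the Dirichlet problem for $-\omega^{-2}\partial_t^2-k^2$, which is invertible.
\end{proof}

The Airy term in $u_0$ solves the equation $pu=0$ with $G$ replaced by $1-2\omega tQ$. The exponential term solves it with $G$ replaced by $1$. Hence \eqref{u0} gives
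\begin{equation}\label{defect}
\|\partial_q^\mu(pu_0)\|\lesssim\chi\,s^2w^{-5/2}+(1-\chi)s^2w^{-3/2}\lesssim w^{3/2}/\delta.
\end{equation}

\section{A symbol class for the combined operator}\label{sec:calc}

\subsection{Almost diagonal operators}
A \emph{weight} is a positive function of $s\ge0$ with $m(s)\le C\langle s-s'\rangle^Cm(s')$, uniformly in $r$ and $\lambda$. Examples are $w$, $\delta$ and $r+s$. We allow functions on $X$ to take values in Hilbert spaces whose norms depend on $s$ and obey the same inequality, such as $\mathcal H_s$ and $\mathcal H_s'$.

Let $\Pi_j=1_{[j,j+1)}(D)$. The squared norm of such a function $u$ is $\sum_j\|\Pi_ju\|_{L^2}^2$, where the $j$-th term uses the fiber norm at $s=j$. With this convention $\mathcal H_s$ gives the space $\mathcal D$, and $\mathcal H_s'$ gives $L^2\times H^{3/2}(X)$.

We write $T\in\J(m)$ if, uniformly in $r$ and $\lambda$,
\begin{equation}\label{blocks}
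\|\Pi_iT\Pi_j\|\le C_Nm(j)\langle i-j\rangle^{-N}\quad\text{for all }N.
\end{equation}
Then $\|T\|\lesssim\sup m$ by Schur's test, and $\J(m)\J(m')\subset\J(mm')$.

A pseudodifferential operator $E\in\Psi^d(X)$ belongs to $\J(\langle s\rangle^d)$, with constants controlled by its seminorms. Indeed, its iterated commutators with $D$ lie in $\Psi^d$, and on the block $(i,j)$ commutation with $D$ acts as $i-j+O(1)$.

If $T\in\J(1)$ has a uniformly bounded inverse, then $T^{-1}\in\J(1)$; this is a version of Jaffard's lemma \cite{Ja}. To see it, let $U_\theta=\sum e^{ij\theta}\Pi_j$. The Fourier coefficients of $U_\theta TU_\theta^{-1}$ are the diagonals of $T$. So $T\in\J(1)$ means that this function of $\theta$ is smooth in norm with uniform bounds, and that property passes to the inverse.

We say that $T\in\J(m)$ \emph{for $s$ in an interval} if \eqref{blocks} holds for $j$ in that interval. If this is so with $m=(r+s)^{-N}$ for every $N$, we call $T$ \emph{negligible} there. All our operators lie in $\J((r+s)^C)$ for some $C$, so their blocks with $|i-j|\gtrsim r+j$ are negligible. Products may therefore be estimated separately on overlapping intervals of $s/r$.

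\subsection{Quantization}
Let $S(m)$ consist of the operator-valued functions $f(q,s)$ on $S^*X\times[0,\infty)$ such that, in the fiber norms at $s$,
\[
\|\partial_q^\mu\partial_s^if\|\lesssim m\delta^{-i}\quad(i=0,1),\qquad
\|\partial_q^\mu f\|\lesssim m\min(1,\langle s\rangle/r)\quad(\mu\ne0).
\]
Fix a continuous linear map $\op:C^\infty(S^*X)\to\Psi^0(X)$ such that $\op(e)$ has principal symbol $e$ and $\op(1)=1$. Expand $f=\sum_{l\ge0}e_l(q)f_l(s)$ in eigenfunctions of a Laplacian on $S^*X$, with $e_0=1$, and put
\[
\Op(f)=\sum_l\op(e_l)f_l(D).
\]
The $f_l$ decay rapidly in $l$, while the seminorms of $\op(e_l)$ grow polynomially. So $\Op(f)\in\J(m)$, and this uses only the bounds $\|\partial_q^\mu f\|\lesssim m$.

\begin{lem}\label{lem:calc}
Let $f\in S(m)$, $f'\in S(m')$, and let $E\in\Psi^0(X)$ be fixed. Then
\[
\Op(f)\Op(f')-\Op(ff')\in\J(mm'/\delta),\qquad[E,\Op(f)]\in\J(m/\delta).
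\]
\end{lem}
\begin{proof}
We have
\[
\Pi_i[f_l(D),E]\Pi_j=(f_l(D)-f_l(j))\Pi_iE\Pi_j-\Pi_iE\Pi_j(f_l(D)-f_l(j))
\]
and $\|f_l(s)-f_l(j)\|\lesssim\langle l\rangle^{-N}(m/\delta)(j)\langle s-j\rangle^C$. Hence $[f_l(D),E]\in\J(m/\delta)$, with rapid decay in $l$. This allows us to move all functions of $D$ to the right.

The remaining errors contain $\op(e_l)\op(e_{l'})-\op(e_le_{l'})$ or $[E,\op(e_l)]$. These operators lie in $\Psi^{-1}$ and vanish for $l=0$. So they gain the factor $\langle s\rangle^{-1}\min(1,\langle s\rangle/r)\lesssim1/\delta$.
\end{proof}

\section{Global problems}\label{sec:global}

\subsection{Outgoing Cauchy data}
Consider the holomorphic family
\[
\mathcal P=\binom{P-k^2}{\Gamma}:\mathcal D\to L^2\times H^{3/2}(X),\qquad\Gamma=\Op(\alpha)\gamma_0+\Op(\beta)\gamma_\nu.
\]

\begin{prop}\label{prop:scalar}
For large $r$ and all $\lambda\in\Lambda_r$, $\mathcal P$ is invertible and $\mathcal P^{-1}\in\J(1)$. Put $\mathbf Kg=\mathcal P^{-1}(0,g)$, $\mathbf A=\gamma_0\mathbf K$ and $\mathbf B=\gamma_\nu\mathbf K$. With the unweighted norm on $g$,
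\begin{equation}\label{cauchy}
\begin{gathered}
\mathbf K-\Op(u_0)\in\J(w^{3/2}/\delta),\\
\mathbf A-\Op(a)\in\J(1/\delta),\qquad\mathbf B-\Op(b)\in\J(w/\delta).
\end{gathered}
\end{equation}
The map $g\mapsto(\mathbf Ag,\mathbf Bg)$ is a bijection from germs on $X$ to the Cauchy data of $k$-outgoing germs. The outgoing germ is holomorphic if and only if $g$ is.
\end{prop}
\begin{proof}
We have $|s\,\partial_q^\mu G|\lesssim W/\delta$, and $|\partial_q^\mu G|\lesssim\hat t(1+t)^{-2}$ for $\mu\ne0$. Together with \eqref{AB} and Cauchy's inequalities for the boundary row, this gives $\mathfrak p\in S(1)$. By Lemma \ref{lem:model}, $\mathfrak p^{-1}\in S(1)$ as well.

The difference $P-k^2-\Op(p)$ is $(1+t)^{-2}$ times a bounded family in $\Psi^1(X)$. So it lies in $\J(\langle s\rangle/w^2)\subset\J(1/\delta)$. The difference $\Gamma-\Op(\gamma)=-\frac12\Op(\beta)H\gamma_0$ is also in $\J(1/\delta)$. By Lemma \ref{lem:calc}, $\Op(\mathfrak p^{-1})$ inverts $\mathcal P$ on both sides up to $O(r^{-1/3})$. This proves the first assertion.

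By \eqref{u0}, $u_0\in S(w^{3/2})$ with values in $\mathcal H_s$. By \eqref{row} and \eqref{defect}, $\mathcal P\Op(u_0)-\binom01\in\J(w^{3/2}/\delta)$. Applying $\mathcal P^{-1}$ and then \eqref{trace} gives \eqref{cauchy}.

Lemma \ref{lem:scale} shows that $\mathbf B=N(k)\mathbf A$, and that $\mathbf A$ is injective outside a discrete set of $\lambda$. For fixed $r$, $\mathbf A-1$ gains one derivative on every Sobolev space, so $\mathbf A^{-1}$ is meromorphic on $C^\infty(X)$. This gives the bijection. The last assertion follows from (a) and the identity $\Op(\alpha)\mathbf A+\Op(\beta)\mathbf B=1$.
\end{proof}

\subsection{High tangential frequencies}
We now attach the indices $P,S$ to the objects built from $c_P,c_S$. The splitting $u=\nabla\varphi+v$ degenerates for $s\gg r$, and there we need a finer estimate. Fix a large constant $C_2$.

\begin{lem}\label{lem:high}
For $s\ge C_2r$, the operators $\mathbf A_P-1$ and $\mathbf A_S-1$ are negligible, and
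\[
\mathbf B_P-\mathbf B_S-(n_P-n_S)(D)\in\J(r^2/s^2).
\]
\end{lem}
\begin{proof}
Beyond the glancing zones $\Gamma-\gamma_0$ is negligible, which gives the first claim. There we also have $w\asymp\delta\asymp s$, and $W\asymp s^2$ on compact intervals of $t$. Thus $[P,\psi]\in\J(1/s)$ for $\psi\in C_c^\infty([0,\infty))$.

If $\psi=0$ near $0$, then $\psi\mathbf K=\mathcal P^{-1}([P,\psi]\mathbf K,0)$. Iterating with nested cutoffs shows that $\psi\mathbf K$ is negligible. Now take $\psi=1$ near $0$. By \eqref{cauchy},
\begin{equation}\label{diff}
\mathcal P_S\,\psi(\mathbf K_P-\mathbf K_S)=\big((k_P^2-k_S^2)\psi e^{\omega tn_P(D)},0\big)+\J(r^2s^{-3/2}).
\end{equation}

Let $\mathbf V=\psi(e^{\omega tn_P(D)}-e^{\omega tn_S(D)})$. Since $n_P-n_S=O(r^2/s)$, its symbol is $O(r^2s^{-1}te^{-st/C})$. On $\supp\psi$ we have $R(\omega t)-D^2\in t\Psi^2+\Psi^1$. Hence $\mathcal P_S\mathbf V$ is also given by the right side of \eqref{diff}, and
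\[
\psi(\mathbf K_P-\mathbf K_S)-\mathbf V\in\J(r^2s^{-3/2}).
\]
It remains to apply $\gamma_\nu\in\J(s^{-1/2})$.
\end{proof}

\subsection{Reduction to a diagonal operator}
Let $F(\lambda)$ be a holomorphic family with $F-1$ compact. Its \emph{multiplicity} at $\lambda_*$ is the dimension of the space of principal parts of meromorphic $g$ for which $Fg$ is holomorphic. By the factorization theorem of \cite{GS}, a finite multiplicity equals $\frac1{2\pi i}\tr\oint F^{-1}F'\,d\lambda$.

\begin{prop}\label{prop:diag}
Let $\varepsilon$ be small and $r$ large. Let $\lambda\in\Lambda_r$, with $\Im\lambda<-1$ in case {\rm(F)}. There is a holomorphic family $F(\lambda)$ on $L^2(X;\mathbb C^d)$, $d=3$ or $4$, with $F-1$ compact and with multiplicity $m(\lambda)+m_D(\lambda/c_S)$, such that
\begin{equation}\label{diag}
\|F-\diag(\Op(f_1),\dots,\Op(f_d))\|\lesssim r^{-1/3}+1_{\rm(F)}|\Im\lambda|^{-1}.
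\end{equation}
The last term is present only in case {\rm(F)}. The symbols $f_i$ are as follows:
\[
\begin{array}{l|cccc}
&\varphi&v_1&v_2&v_3\\\hline
{\rm(M)}&&a_S&a_S&b_S/n_S\\
{\rm(C)}&a_P&a_S&a_S&a_S\\
{\rm(F)},\ \lambda_0\ne0&a_P&a_S&b_S/n_S&a_S\\
{\rm(F)},\ \lambda_0=0&b_P/n_P&a_S&b_S/n_S&a_S.
\end{array}
\]
\end{prop}

\begin{proof}
\emph{Step 1: the boundary matrix.} Since $X$ is diffeomorphic to a sphere, every $\mathbb C^3$-valued function on $X$ has a unique decomposition
\[
v=\nabla_XD^{-1}v_1+\nu\times\nabla_XD^{-1}v_2+v_3\nu,
\]
with $v_1,v_2$ of mean zero. The map $v\mapsto(v_1,v_2,v_3)$ is unitary and its entries are in $\Psi^0$. By Lemma \ref{lem:calc}, the estimates for $\mathbf A$ and $\mathbf B$ in \eqref{cauchy} and in Lemma \ref{lem:high} remain valid in these components.

Let $\varphi$ and $v$ have the Cauchy data $(\mathbf A_Pg_0,\mathbf B_Pg_0)$ and $(\mathbf A_Sg',\mathbf B_Sg')$. Let $T(g_0,g')$ consist of the components of $\mathcal B(\nabla\varphi+v)$, followed by $\Div v|_X$. In case (F) we divide the traction by $\mu_0$ and subtract $(\lambda_0/\mu_0)\Div v$ from its normal component. These quantities are expressed through the Cauchy data by
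\begin{gather*}
\nabla\varphi=\nabla_X\varphi+\nu\,\partial_\nu\varphi,\qquad\Div v=(\partial_\nu v)_3-Dv_1+Hv_3,\\
(\nabla^2\varphi)\nu=\nabla_X\partial_\nu\varphi-\mathsf S\nabla_X\varphi+\nu\big((D^2-k_P^2)\varphi-H\partial_\nu\varphi\big),\\
(\nabla v+\nabla v^t)\nu=\partial_\nu v+\nu(\partial_\nu v)_3+\nabla_Xv_3-\mathsf Sv_{\rm tan},
\end{gather*}
where $\mathsf S$ is the shape operator.

Write $\mathbf A=\diag(\mathbf A_P,\mathbf A_S)$, and similarly for $\mathbf B,a,b,n$. Apart from the terms containing $H$ or $\mathsf S$, we get $T=\mathsf L_0(D)\mathbf A+\mathsf L_1(D)\mathbf B$. The matrix $\mathsf L=\mathsf L_0+\mathsf L_1n$ is, in cases (M), (C), (F) respectively,
\[
\begin{pmatrix}1&0&0\\0&1&0\\-s&0&n_S\end{pmatrix},\quad
\begin{pmatrix}s&1&0&0\\0&0&1&0\\n_P&0&0&1\\0&-s&0&n_S\end{pmatrix},\quad
\begin{pmatrix}2sn_P&n_S&0&s\\0&0&n_S&0\\2s^2-k_S^2&0&0&2n_S\\0&-s&0&n_S\end{pmatrix}.
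\]
Here $\mathsf L_1n$ consists of the entries that contain $n_P$ or $n_S$.

We give $g_0$ the weight $r^2/(r+s)$, the traction and divergence rows the weight $1/(r+s)$, and all other components the weight $1$. In Steps 2 and 3 we work on $s\le5C_2r$. There $\mathsf L_0$ and $\mathsf L_1n$ are bounded, and the curvature terms lie in $\J(1/r)$.

\emph{Step 2: the inverse of $\mathsf L$.} Up to sign, the three determinants are
\[
n_S,\qquad s^2-n_Pn_S,\qquad n_S\Delta_R,\quad\text{where }\Delta_R=4s^2n_Pn_S-(2s^2-k_S^2)(s^2+n_S^2).
\]
Up to $O(r^{2/3})$, $n$ equals $i(k_0^2-s^2)^{1/2}$ for $s\le k_0$ and $-(s^2-k_0^2)^{1/2}$ for $s\ge k_0$. We first examine the determinants with these values and with $\lambda$ real. Then $s^2-n_Pn_S$ has positive real part, and $\Delta_R=4s^2n_Pn_S-(2s^2-k_S^2)^2$.

The function $\Delta_R$ is negative for $s<k_P$, nonreal for $k_P<s<k_S$, and negative at $s=k_S$. It vanishes at $s=k_P$ exactly when $k_S^2=2k_P^2$, that is, when $\lambda_0=0$. For $s>k_S$ and $x=k_S^2/s^2$,
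\[
-s^{-4}\Delta_R=(2-x)^2-4\big((1-x)(1-xc_S^2/c_P^2)\big)^{1/2}.
\]
This function of $x$ is strictly convex, vanishes at $0$ with negative derivative, and is positive at $1$. So it has exactly one zero in $(0,1)$, and that zero is simple. It is the Rayleigh root $s=\lambda/c_R$, with $c_R<c_S$. We take $\varepsilon$ so small that the glancing zones of $c_P$, $c_S$ and $c_R$ are disjoint.

Now let $\lambda$ be complex again. In the zone of $c_R$, $\Delta_R$ is holomorphic and homogeneous in $(s,\lambda)$, so $|\Delta_R|\gtrsim r^3|s-\lambda/c_R|$. If $\lambda_0=0$, then in the zone of $c_P$
\[
|\Delta_R|=4|s^2n_Pn_S-(s^2-k_P^2)^2|\gtrsim r^3w_P,
\]
because $w_P\lesssim\varepsilon^{1/2}r$ there. Altogether,
\begin{equation}\label{Linv}
\|\mathsf L^{-1}\|\lesssim\varrho:=1+\frac r{w_P}+\frac r{w_S}+1_{\rm(F)}\frac r{|s-\lambda/c_R|},
\end{equation}
and $\varrho$ is a weight.

Put $Z=\mathsf L^{-1}\mathsf L_1n$, so that $1-Z=\mathsf L^{-1}\mathsf L_0$. Let $e$ be the coordinate vector of a column with speed $c$. We claim that in the glancing zone of $c$,
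\begin{equation}\label{Z}
Ze=\begin{cases}O(w/r)&\text{if the column is marked $a$ in the table,}\\ e+O(w/r)&\text{if it is marked $b/n$.}\end{cases}
\end{equation}
In case (M), $Z=\diag(0,0,1)$. In case (F) the column $v_2$ splits off, and for it $Ze=e$. For the column $\varphi$ in case (F) with $\lambda_0=0$, the only entry of $\mathsf L_0e$ is $2(s^2-k_P^2)$. So $\mathsf L_0e=O(w_P^2/r^2)$, and \eqref{Linv} gives the claim. In every other case the inverse is bounded in the zone, once $v_2$ has been split off, and $\mathsf L_1ne=O(w/r)$.

\emph{Step 3: decoupling.} Consider the errors in \eqref{cauchy} for the speed $c$. In $\mathsf L(D)^{-1}T$ they appear as elements of $\J(1/\delta)$, multiplied by the columns of $Z(D)$ or $1-Z(D)$ with that speed. In the zone of $c$ these columns are bounded, by \eqref{Z}. Outside it they are $O(\varrho)$, and $\delta\asymp r$. Hence, by Lemma \ref{lem:calc},
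\[
\mathsf L(D)^{-1}T=1+(1-Z(D))\Op(a-1)+Z(D)\Op(b/n-1)+\J(r^{-1/3}+\varrho/r).
\]
The symbols $a-1$ and $b/n-1$ lie in $S(r^{1/3}/\delta)$ and are supported well inside their own glancing zones. There $(w/r)(r^{1/3}/\delta)\lesssim r^{-1/3}$. So \eqref{Z} gives
\begin{equation}\label{low}
\mathsf L(D)^{-1}T-\diag(\Op(f_i))\in\J(r^{-1/3}+\varrho/r)\quad\text{for }s\le5C_2r.
\end{equation}

\emph{Step 4: large $s$.} For $s\ge C_2r$, the columns of $T-\mathsf L(D)$ that act on $g'$ lie in $\J(1/s)$, by \eqref{cauchy}. In the elastic cases the column of $g_0$ must be modified. Let $\mathbf Y=\nabla_X\mathbf A_P+\nu\mathbf B_P$, so that $\mathbf Yg_0=\nabla\varphi|_X$. Let $\chi_\infty$ be a smooth function of $s/r$, equal to $0$ for $s\le2C_2r$ and to $1$ for $s\ge3C_2r$. Put
\begin{align*}
\mathbf C(g_0,g')&=(g_0,\,g'-\mathbf Y\chi_\infty(D)g_0),\\
\mathsf C(g_0,g')&=(g_0,\,g'-\chi_\infty\cdot(s,0,n_P)g_0).
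\end{align*}
In case (M) put $\mathbf C=\mathsf C=1$. The operator $\mathbf C$ is holomorphic in $\lambda$ and invertible on smooth functions. For $s\le5C_2r$ we have $\mathbf C-\mathsf C(D)\in\J(1/r)$, and $\mathsf C^{\pm1}$ are bounded.

We compute $T\mathbf C(g_0,0)$ for $s\ge4C_2r$. The field $\nabla\varphi$ is $k_P$-outgoing, so its Cauchy data are $(\mathbf A_Pg_1,\mathbf B_Pg_1)$, where
\[
g_1=\Op(\alpha_P)\nabla\varphi|_X+\Op(\beta_P)\partial_\nu\nabla\varphi.
\]
Up to a negligible operator, $g_1=\mathbf Yg_0$. By Lemma \ref{lem:high}, the trace of $u=\nabla\varphi+v$ is then negligible, and
\[
\partial_\nu u=(n_P-n_S)(D)\,(D,0,n_P(D))g_0+\J(r^2/s)g_0.
\]
Since $\Div v=\Div u+k_P^2\varphi$, each row of $T$ is determined by $\varphi|_X$ and the Cauchy data of $u$. Substituting, we obtain the symbols
\[
(0,\,0,\,0,\,s^2-n_Pn_S),\qquad\big(s(n_P-n_S),\,0,\,2s^2-k_S^2-2n_Pn_S,\,s^2-n_Pn_S\big)
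\]
in cases (C) and (F). The errors are negligible in the displacement rows and lie in $\J(r^2/s)$ in the others. These symbols are the first columns of $\mathsf{LC}$. In the weighted norms we therefore have
\begin{equation}\label{highT}
T\mathbf C-(\mathsf{LC})(D)\in\J(1/s)\quad\text{for }s\ge4C_2r.
\end{equation}

For $s\ge C_2r$ we have $n_Pn_S=s^2-\frac12(k_P^2+k_S^2)+O(r^4/s^2)$. So the entries of the two columns above are $O(r^2)$. Also $|s^2-n_Pn_S|\asymp r^2$ and $|\Delta_R|\asymp r^2s^2$. In the weighted norms, $\mathsf{LC}$ is thus bounded there and its determinant is bounded below. Hence its inverse is bounded.

\emph{Step 5: conclusion.} Define $F=(\mathsf{LC})(D)^{-1}T\mathbf C$. We conjugate it by the weight of $g_0$, and extend it by the identity to the constants missing from $v_1$ and $v_2$. The effect of these two operations on $\Op(f_i)$ is $O(r^{-1/3})$. Since $\mathsf C=1$ near the glancing zones, \eqref{low} and \eqref{highT} give \eqref{diag}.

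By \eqref{highT}, $F-1$ gains one derivative, so it is compact. If $Fg$ is holomorphic, then $g$ and $(1-F)g$ have the same principal part, which is therefore smooth. The factors $(\mathsf{LC})(D)$ and $\mathbf C$ are holomorphic isomorphisms on smooth functions. So by Proposition \ref{prop:scalar} the multiplicity of $F$ is $\dim\mathcal N'$, and Lemma \ref{lem:ext} finishes the proof.
\end{proof}

For the scalar Dirichlet problem we take $F=\mathbf A$. For the condition $\partial_\nu u+\eta u=0$, with $\eta\in C^\infty(X)$, we take $F=n(D)^{-1}(\mathbf B+\eta\mathbf A)$. By Lemma \ref{lem:mult} and Proposition \ref{prop:scalar}, these families have the multiplicities of the scalar resonances. They differ from $\Op(a)$ and $\Op(b/n)$ by $O(r^{-1/3})$, so the next section applies to them too.

\section{Proof of the theorems}\label{sec:proof}

\subsection{Resonance bands}
Write $y(\lambda)=-\Im\lambda/(\Re\lambda)^{1/3}$.

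\begin{lem}\label{lem:lower}
Let $f$ be $a$ or $b/n$ for the speed $c$, and let $z$ run over the $\zeta_j$ or the $\zeta_j'$ respectively. If $0<\eta\le1$ and $\dist(y(\lambda),I(c,z))\ge\eta$ for all $z$, then
\[
\|\Op(f)u\|\ge(\eta/C-Cr^{-1/3})\|u\|.
\]
\end{lem}
\begin{proof}
For the finitely many $z$ with $-z\in\mathcal Z$, put
\[
h_z=(s^2-k^2+\omega^{-2}z\chi\ell^2)/w^2\in S(1).
\]
Where $\chi=1$ we have $h_z=\omega^{-2}\ell^2(\zeta+z)/w^2$. Elsewhere $|h_z|\asymp1$ and $|f|\asymp1$. By \eqref{AB}, it follows that $f=f_0\prod h_z$ with $f_0,1/f_0\in S(1)$. Hence
\begin{equation}\label{factor}
\Op(f)=\Op(f_0)\prod_z\Op(h_z)+O(r^{-1/3}),
\end{equation}
and $\Op(f_0)$ has a uniformly bounded inverse.

By the sharp G\aa rding inequality, there are self-adjoint $E_\pm\in\Psi^0(X)$ with principal symbol $(2Q)^{2/3}$ such that $E_-\ge\min(2Q)^{2/3}$ and $E_+\le\max(2Q)^{2/3}$. Since $|\chi s^{4/3}-k_0^{4/3}|\lesssim r^{-2/3}w^2$, for either sign
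\[
\Op(h_z)=H_\pm w(D)^{-2}+O(r^{-2/3}),\qquad H_\pm=D^2-k^2+\omega^{-2}zk_0^{4/3}E_\pm.
\]
Moreover,
\[
\Im\langle H_\pm u,u\rangle=k_0^{4/3}\big\langle(2c^{-2/3}y(\lambda)-z\cos(\pi/6)E_\pm)u,u\big\rangle.
\]
Let $d_z=\dist(y(\lambda),I(c,z))$. Use $E_-$ if $y(\lambda)$ lies to the left of the interval, and $E_+$ otherwise. Then $\|H_\pm u\|\gtrsim d_zr^{4/3}\|u\|$, and so
\[
\|w(D)^2u\|\lesssim\|H_\pm u\|+r^{4/3}\|u\|\lesssim d_z^{-1}\|H_\pm u\|.
\]
We may assume $\eta\ge r^{-1/3}$. Then $\Op(h_z)$ is bounded below by $d_z/C$.

These finitely many intervals have distinct left endpoints and distinct right endpoints, and $y(\lambda)$ lies in none of them. So all but at most one of the $d_z$ exceed a fixed positive constant. The lemma now follows from \eqref{factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bands}]
Take $r=\Re\lambda$. Suppose that neither alternative of the theorem holds, with a large constant $C_*$. The intervals attached to the $f_i$ in Lemma \ref{lem:lower} are the $I(c,z)$ with $(c,z)\in\mathcal M$. Let $2y_0>0$ be the smallest of their left endpoints.

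If $y(\lambda)\ge y_0$, the lemma applies with $\eta=C_*r^{-1/3}$, and the error in \eqref{diag} is $O(r^{-1/3})$. If $y(\lambda)<y_0$, it applies with $\eta=\min(y_0,1)$, and the error is $O(r^{-1/3}+1/C_*)$. In both cases $F(\lambda)$ is injective when $C_*$ is large. It is then invertible, so $m(\lambda)=0$.
\end{proof}

\subsection{Weyl's law}
Take $M=y_2+1$ and consider
\[
\mathcal U=\{\rho_1\le\Re\lambda\le\rho_2,\ y_1\le y(\lambda)\le y_2\},\qquad|\rho_1-r|\le1,\quad|\rho_2-(1+\varepsilon)r|\le1.
\]
Let $\mathcal V_1,\mathcal V_2$ be the closed neighborhoods of radius $y_1r^{1/3}/4$ of its two vertical sides. The next lemma adapts the comparison method of \cite{MM}.

\begin{lem}\label{lem:count}
Let $F_0,F_1$ be uniformly bounded holomorphic families near $\mathcal U\cup\mathcal V_1\cup\mathcal V_2$, invertible on $\partial\mathcal U$, with $F_i-1$ compact. Assume that:
\begin{itemize}
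\item[(i)] on the two curved sides, $\|F_i^{-1}\|\le C$ and $\|F_0^{-1}F_1-1\|<1/2$;
\item[(ii)] for each $l=1,2$ there is an orthogonal projection $\Pi$ of rank at most $N$, $N\ge1$, such that $\|(F_i-1)(1-\Pi)\|<1/5$ on $\mathcal V_l$.
\end{itemize}
Then the total multiplicities of $F_0$ and $F_1$ in $\mathcal U$ differ by $O(N)$.
\end{lem}
\begin{proof}
Compress $F_i-1$ to a subspace of large finite dimension. This preserves the hypotheses and, by the operator Rouch\'e theorem \cite{GS}, the total multiplicities. So we must bound the variation of $\arg\det(F_0^{-1}F_1)$ around $\partial\mathcal U$. On the curved sides, a continuous logarithm of this determinant is $\tr\log(F_0^{-1}F_1)$, defined by the power series.

On $\mathcal V_l$ put $\tilde F_i=1+(F_i-1)(1-\Pi)$ and $d_i=\det(\tilde F_i^{-1}F_i)$. Then
\[
\det(F_0^{-1}F_1)=\frac{d_1}{d_0}\det(\tilde F_0^{-1}\tilde F_1),\qquad\|\tilde F_0^{-1}\tilde F_1-1\|\le\tfrac12.
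\]
So the last determinant has the continuous logarithm $\tr\log(\tilde F_0^{-1}\tilde F_1)$. At a corner of $\mathcal U$, the operators $F_0^{-1}F_1$ and $\tilde F_0^{-1}\tilde F_1$ differ by an operator of rank at most $2N$ and norm at most $1$. The two traces of logarithms therefore differ there by at most $4N$.

It remains to treat $d_i$. Since $\rank(F_i-\tilde F_i)\le N$, we have $|d_i|\le e^{CN}$ on $\mathcal V_l$. By (i), $|d_i|\ge e^{-CN}$ at the corners. After rescaling by $r^{1/3}$, the vertical side has bounded length and $\mathcal V_l$ is a neighborhood of it of fixed radius. Jensen's formula and the Borel--Carath\'eodory inequality then bound the variation of $\arg d_i$ along this side by $O(N)$. Adding the contributions of the four sides proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weyl}]
For $0\le\theta\le1$, define $f_i^\theta$ by the formulas for $f_i$, with $Q$ replaced by $(1-\theta)Q+\theta\min Q$. Put $F^\theta=\diag(\Op(f_i^\theta))$. The estimates \eqref{u0} are uniform in $\theta$, and $\|F^\theta-F^{\theta'}\|\lesssim|\theta-\theta'|$. By \eqref{diag}, $F-F^0=O(r^{-1/3})$ on $\mathcal U\cup\mathcal V_1\cup\mathcal V_2$.

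The deformed curvature takes its values in $[\min Q,\max Q]$, and $y_1,y_2$ lie in gaps. Hence $|f_i^\theta|\ge1/C$ on the curved sides of $\mathcal U$. By Lemma \ref{lem:calc}, $F^\theta$ has a uniformly bounded inverse there, and so does $F$.

For $\mathcal V_l$, let $\Pi$ act in each component of speed $c$ as the spectral projection of $D$ onto $|s-\rho_l/c|\le Lr^{1/3}$. By \eqref{u0}, $\|(F^\theta-1)(1-\Pi)\|\lesssim1/L$, so (ii) holds for a fixed large $L$. The Weyl law on $X$ \cite{Ho} states that
\begin{equation}\label{weylX}
\rank1_{[0,s]}(D)=\frac{\area(X)}{4\pi}s^2+O(s),\qquad s\to\infty.
\end{equation}
In particular, $\rank\Pi=O(r^{4/3})$.

We now apply Lemma \ref{lem:count} to consecutive members of the chain
\[
F,\ F^0,\ F^{1/N_0},\ F^{2/N_0},\ \dots,\ F^1,
\]
where $N_0$ is large and independent of $r$. All but finitely many choices of each $\rho_l$ make these families invertible on the vertical sides. For such choices, the total multiplicities of $F$ and $F^1$ in $\mathcal U$ differ by $O(r^{4/3})$.

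The family $F^1$ is a function of $D$. Each eigenvalue $s$ of $D$ and each Airy zero $-z$ of $f_i^1$ give one simple zero in $\lambda$, determined by $k^2=s^2+\omega^{-2}z(2s^2\min Q)^{2/3}$. At this zero,
\[
\Re\lambda=cs+O(r^{1/3}),\qquad y(\lambda)=\kappa zc^{2/3}+O(r^{-2/3}).
\]
By \eqref{weylX}, each pair $(f_i,z)$ with $I(c,z)\subset(y_1,y_2)$ contributes
\[
\frac{\area(X)}{4\pi c^2}(\rho_2^2-\rho_1^2)+O(r^{4/3})
\]
to the multiplicity in $\mathcal U$. The other pairs contribute nothing.

This computes the sum of $m(\lambda)+m_D(\lambda/c_S)$ over $\mathcal U$. The same argument for $F=\mathbf A_S$ computes the sum of $m_D(\lambda/c_S)$. Subtracting it removes one entry $a_S$ from the table in Proposition \ref{prop:diag}, and what remains is the list $\mathcal M$.

The count is monotone in $\rho_1$ and $\rho_2$, so the result holds for the exceptional choices as well. Summing over the intervals $((1+\varepsilon)^{-j-1}r,(1+\varepsilon)^{-j}r]$ gives \eqref{weyl}.
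\end{proof}

\begin{thebibliography}{OSWZ}
\bibitem[AC]{AC} J. Aguilar and J. M. Combes, \emph{A class of analytic perturbations for one-body Schr\"odinger Hamiltonians}, Comm. Math. Phys. 22 (1971), 269--279.
\bibitem[BLR]{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Scattering frequencies and Gevrey 3 singularities}, Invent. Math. 90 (1987), 77--114.
\bibitem[GS]{GS} I. C. Gohberg and E. I. Sigal, \emph{An operator generalization of the logarithmic residue theorem and Rouch\'e's theorem}, Mat. Sb. 84 (1971), 607--629.
\bibitem[HL]{HL} T. Harg\'e and G. Lebeau, \emph{Diffraction par un convexe}, Invent. Math. 118 (1994), 161--196.
\bibitem[H]{Ho} L. H\"ormander, \emph{The spectral function of an elliptic operator}, Acta Math. 121 (1968), 193--218.
\bibitem[Ja]{Ja} S. Jaffard, \emph{Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990), 461--476.
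\bibitem[J1]{J1} L. Jin, \emph{Resonance-free region in scattering by a strictly convex obstacle}, arXiv:1208.5511.
\bibitem[J2]{J2} L. Jin, \emph{Scattering resonances of convex obstacles for general boundary conditions}, arXiv:1401.4741.
\bibitem[LK]{LK} B. R. Levy and J. B. Keller, \emph{Diffraction by a smooth object}, Comm. Pure Appl. Math. 12 (1959), 159--209.
\bibitem[MM]{MM} A. S. Markus and V. I. Matsaev, \emph{Comparison theorems for spectra of linear operators and spectral asymptotics}, Trudy Moskov. Mat. Obshch. 45 (1982), 133--181.
\bibitem[OSWZ]{OSWZ} I. Oltman, E. A. Spence, J. Wunsch and Y. J. Zou, \emph{Maxwell's equations in exterior domains: nontrapping resolvent estimates and analysis of PML truncation}, arXiv:2612.07811.
\bibitem[O]{Ol} F. W. J. Olver, \emph{The asymptotic expansion of Bessel functions of large order}, Philos. Trans. Roy. Soc. London A 247 (1954), 328--368.
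\bibitem[Sj]{Sj} J. Sj\"ostrand, \emph{Weyl law for semi-classical resonances with randomly perturbed potentials}, arXiv:1111.3549.
\bibitem[SjV]{SjV} J. Sj\"ostrand and G. Vodev, \emph{Asymptotics of the number of Rayleigh resonances}, Math. Ann. 309 (1997), 287--306.
\bibitem[SZ1]{SZ1} J. Sj\"ostrand and M. Zworski, \emph{The complex scaling method for scattering by strictly convex obstacles}, Ark. Mat. 33 (1995), 135--172.
\bibitem[SZ2]{SZ2} J. Sj\"ostrand and M. Zworski, \emph{Asymptotic distribution of resonances for convex obstacles}, Acta Math. 183 (1999), 191--253.
\bibitem[SV1]{SV1} P. Stefanov and G. Vodev, \emph{Distribution of resonances for the Neumann problem in linear elasticity outside a ball}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 60 (1994), 303--321.
\bibitem[SV2]{SV2} P. Stefanov and G. Vodev, \emph{Distribution of resonances for the Neumann problem in linear elasticity outside a strictly convex body}, Duke Math. J. 78 (1995), 677--714.
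\bibitem[Wa]{Wa} A. Waters, \emph{Spectral theory for transmission problems and resonances for transparent balls}, arXiv:2610.41638.
\bibitem[W]{W} G. N. Watson, \emph{The diffraction of electric waves by the earth}, Proc. Roy. Soc. London A 95 (1918), 83--99.
\end{thebibliography}
\end{document}
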